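\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{main}{Single Bracket Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On representation of functions by a single Poisson bracket}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth function of zero mean on a closed connected symplectic manifold is the Poisson bracket of two smooth functions. Thus the Lie algebra of Hamiltonian vector fields has bracket width one. No assumption is made on the zeros or the critical points of the function. The proof uses a symplectic rearrangement to make the integrals of the function along a Hamiltonian flow uniformly small, and then eliminates the remaining error exactly. As a consequence, every element of trace zero in a deformation quantization of the manifold is a single commutator.
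\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. All functions are real and of class $C^\infty$. Integrals over $M$ are taken with respect to the Liouville measure of total mass one. A Poisson bracket always lies in the space
$$
C_0^\infty(M)=\Big\{h\in C^\infty(M):\ \int h=0\Big\},
$$
which is isomorphic to the Lie algebra of Hamiltonian vector fields. It is classical that this Lie algebra is perfect \cite{Ca,ALD}: each of its elements has the form
\begin{equation}\label{sum}
h=\{f_1,g_1\}+\dots+\{f_N,g_N\}.
\end{equation}
The least $N$ that serves for all $h$ is called the {\it bracket width} \cite{DKR}. Our purpose is to determine it.

There are analogies pointing in both directions. A matrix of trace zero is a single commutator \cite{Sh,AM}, and so is every element of a finite dimensional complex simple Lie algebra \cite{Br}. On the other hand, simple groups of symplectic diffeomorphisms can have infinite commutator width. This was discovered by Barge and Ghys \cite{BG}, and it holds for the Hamiltonian groups of closed oriented surfaces and of complex projective spaces \cite{GG,EP}. Dubouloz, Kunyavski\u\i\ and Regeta \cite{DKR} took up the corresponding problem for infinite dimensional Lie algebras, and found simple Lie algebras of algebraic vector fields of width greater than one. As far as we know, the width of $C_0^\infty(M)$ has remained undetermined.

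Upper bounds for $N$ are obtained by fixing the $f_i$, which makes (\ref{sum}) a linear equation. The components of an embedding of $M$ into $\R^{4n}$ give $N\le 4n$. Two functions suffice if their Hamiltonian fields satisfy H\"ormander's bracket condition. The equation
\begin{equation}\label{eq}
\{f,g\}=h
\end{equation}
cannot be treated in this way. It forces $h$ to vanish at the critical points of $f$, and to have zero integral with respect to every invariant measure of the Hamiltonian flow of $f$. Hence the global dynamics of $f$ must be adapted exactly to $h$.

For $n=1$, (\ref{eq}) is the equation of prescribed Jacobian. On Euclidean domains it was solved without sign conditions by Cupini, Dacorogna and Kneuss \cite{CDK} and by Kneuss \cite{Kn}. In higher dimensions the closest results known to us are those of Buhovsky and Ostrover \cite{BO} and Buhovsky and Stoki\'c \cite{BS}. They express a function as a linear combination of symplectic rearrangements of a fixed function, with bounds depending only on its uniform norm.

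\begin{dfn}
A pair of functions $(f,g)$ is called {\em regular} if the linearization $(u,v)\mapsto\{u,g\}+\{f,v\}$ maps $C^\infty(M)^2$ onto $C_0^\infty(M)$.
\end{dfn}

Our main result is the following.

\begin{main}
For every $h\in C_0^\infty(M)$ there exist $f,g\in C^\infty(M)$ such that $\{f,g\}=h$. If $h\not\equiv0$, the pair $(f,g)$ can be chosen regular.
\end{main}

Polterovich observed that two sequences of functions tending uniformly to zero can have a fixed nonzero Poisson bracket (see \cite{Hu}). The theorem determines which brackets occur.

\begin{cor}\label{cor1}
For every $h\in C^\infty_0(M)$ there are functions $f_k,g_k$ tending uniformly to zero such that $\{f_k,g_k\}=h$ for all $k$.
\end{cor}

Regularity allows us to quantize the theorem. Let $\star$ be a differential star product on $C^\infty(M)[[\nu]]$, with $a\star b-b\star a=\nu\{a,b\}+O(\nu^2)$. By \cite{Fe,NT} it has a trace, that is, an $\R[[\nu]]$-linear functional $\operatorname{Tr}a=\int a+O(\nu)$ vanishing on commutators.

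\begin{cor}\label{cor2}
An element of $C^\infty(M)[[\nu]]$ has the form $\nu^{-1}(F\star G-G\star F)$ if and only if its trace is zero.
\end{cor}

Solvability of (\ref{eq}) is not affected if $h$ is replaced by a {\it rearrangement} $h\circ\psi$, where $\psi$ is a symplectomorphism. We first construct a function $f$ for which (\ref{eq}) can be solved near the critical points. We then rearrange $h$ so that the error has small integrals along all orbits of $f$. This destroys any control of the derivatives of the error. The central step, Theorem \ref{control}, shows that such an error can still be eliminated exactly.

Section \ref{s2} contains notation and a local inversion lemma. The equation (\ref{eq}) is solved in Section \ref{s3}. Regularity and the two corollaries are proved in Section \ref{s4}, and Section \ref{s5} gives examples and open problems. The Appendix proves the version of a lemma of Katok \cite{Ka} that we need.

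\section{Preliminaries on Hamiltonian flows}\label{s2}

The Hamiltonian field of $f$ is defined by $X_fu=\{f,u\}$. In Darboux coordinates its equations are $\dot q_i=\p f/\p p_i$, $\dot p_i=-\p f/\p q_i$, and $[X_f,X_g]=X_{\{f,g\}}$. We write $\phi^t$ for the flow of $X_f$. Unless otherwise stated, an orbit is an orbit of this flow. Put
$$
\|u\|_f=\sup\Big\{\Big|\int_0^su(\phi^tx)\,dt\Big|:\ x\in M,\ 0\le s\le1\Big\}.
$$
This quantity is invariant under the flow. Invariance of the measure and integration by parts in $t$ give
\begin{equation}\label{norm}
\Big|\int u\,\Big|\le\|u\|_f,\qquad \|\chi u\|_f\le(\|\chi\|_\infty+\|X_f\chi\|_\infty)\,\|u\|_f .
\end{equation}

Every point with $df\ne0$ lies in a Darboux chart in which $X_f=(1,\dots,1)$. Indeed, one takes $f$ as a Darboux coordinate and then makes a linear symplectic change. We call such charts {\it standard}. A {\it box} is a closed parallelepiped in a standard chart, with one edge direction parallel to $X_f$ and with $df\ne0$ on each of the other edge directions. On a box $B=I\times\Sigma$ we use affine coordinates $(t,y_1,\dots,y_{2n-1})$ along the edges, with $X_f=\p_t$. A function $u\in C_c^\infty(\Int B)$ lies in $X_fC_c^\infty(\Int B)$ if and only if $\int u\,dt\equiv0$.

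A {\it cell} is a compact convex body in some coordinate chart. Removing finitely many disjoint cells, or their interiors, does not disconnect a connected open subset of $M$ containing them.

A pair $(f,g)$ is {\it generating} at $x$ if $X_f$, $X_g$ and their iterated commutators span $T_xM$. On a compact set of such points commutators of bounded length suffice, and the property is stable under perturbations that are small in a suitable $C^k$ norm.

\begin{dfn}
A point is {\em good} for $(f,h)$ if $X_fh\ne0$ and $(f,h)$ is generating at this point. A box is good if all its points are good.
\end{dfn}

The good points form an open set. If $\{f,g\}=h$ near a good point, then $(f,g)$ is generating there.

\begin{lem}\label{div}
Let $\Sigma\subset\R^d$ be a product of closed intervals and let $C\subset\Int\Sigma$ be compact. Every $E$ supported in $C$ with $\int E=0$ can be written as $E=\sum\p_iV_i$, where the $V_i$ are supported in a fixed compact subset of $\Int\Sigma$ and
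$$
\|V_i\|_{C^k}\le c_k\|E\|_{C^k},\qquad \|\p_iV_i\|_\infty\le c\,\|E\|_\infty .
$$
\end{lem}

\begin{proof}
Fix bump functions $\zeta_i(y_i)$ of integral one. Put $E_0=E$ and $E_i=\zeta_i\int E_{i-1}\,dy_i$. Then $E_d=0$. Take for $V_i$ the compactly supported primitive of $E_{i-1}-E_i$ with respect to $y_i$.
\end{proof}

We use the following form of the Nash--Gromov implicit function theorem. It follows from the Main Theorem of \cite[2.3.2]{Gr}, the assertion on supports being a consequence of the normalization and locality properties stated there.

\begin{thm}\label{NG}
Let $\mathcal D$ be a smooth nonlinear differential operator on vector functions on a closed parallelepiped $B$. Suppose that, over an open subset $\mathcal A$ of a finite jet space, its linearization has a right inverse which is a linear differential operator with coefficients depending smoothly on the jet. Let the jets of $u_0$ lie in $\mathcal A$, let $C\subset\Int B$ be compact and let $\eta>0$. Then there are $k$ and $\ve>0$ with the following property. If $\supp V\subset C$ and $\|u-u_0\|_{C^k}+\|V\|_{C^k}<\ve$, there is $u'$ with
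$$
\mathcal Du'=\mathcal Du+V,\qquad u'-u\in C_c^\infty(\Int B),\qquad \|u'-u\|_{C^1}<\eta .
$$
\end{thm}

\begin{lem}\label{small}
Let $(f,g_0)$ be generating on a closed parallelepiped $B$ in a Darboux chart. Let $C\subset\Int B$ be compact and let $\eta>0$. Consider functions $e$ supported in $C$ with $\int e=0$.

(a) Each such $e$ equals $X_fa+X_{g_0}b$ for some $a,b\in C_c^\infty(\Int B)$.

(b) There are $k$ and $\ve>0$ such that, whenever $\|g-g_0\|_{C^k}+\|e\|_{C^k}<\ve$, the equation $\{f',g'\}=\{f,g\}+e$ has a solution with $f'-f,\ g'-g\in C_c^\infty(\Int B)$ and $\|f'-f\|_{C^1}<\eta$.
\end{lem}

\begin{proof}
For a bivector field $\Lambda$ put $(\dv\Lambda)^i=\sum_j\p_j\Lambda^{ij}$. Consider the operator
$$
\mathcal D(f,g,\Lambda)=gX_f+\dv\Lambda,\qquad\text{for which}\quad \dv\mathcal D(f,g,\Lambda)=\{f,g\}.
$$
We have $gX_u=X_{gu}-uX_g$, and $X_{gu}$ is the divergence of $gu$ times a constant bivector. So, after an invertible pointwise change of the unknowns, the linearization of $\mathcal D$ becomes
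$$
L(a,b,\Lambda)=aX_f+bX_g+\dv\Lambda .
$$
Call a divergence free field $Y$ attainable if the map $u\mapsto uY$ is the composition of a linear differential operator with $L$. The fields $X_f$ and $X_g$ are attainable. For divergence free $Y,Z$ one has
$$
u\,[Y,Z]=(Zu)\,Y-(Yu)\,Z-\dv(u\,Y\wedge Z),
$$
where $(Y\wedge Z)^{ij}=Y^iZ^j-Z^iY^j$. Hence all iterated commutators are attainable. If the commutators $Y_1,\dots,Y_m$ span, the matrix $G=\sum Y_jY_j^{T}$ is invertible, and any vector field is $V=\sum_j\langle Y_j,G^{-1}V\rangle Y_j$. This gives a right inverse of $L$. It is a differential operator whose coefficients are rational in the derivatives of $f$ and $g$, with powers of $\det G$ as denominators.

Write $e=\dv V$ by Lemma \ref{div}. Applying the right inverse to $V$ and taking the divergence proves (a). Theorem \ref{NG} with $u_0=(f,g_0,0)$ proves (b) in the same way.
\end{proof}

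\section{Proof of the Single Bracket Theorem}\label{s3}

We begin with the local part of the argument. Let $B$ be a box and let $v$ be a constant vector in its chart. Define
$$
\Phi_v(z,s)=\frac1{2\pi}\int_0^{2\pi}\int_0^{s\cos\theta}h(z+rv)\,dr\,d\theta
=\frac{s^2}4\,\p_vh(z)+O(s^3).
$$
The next lemma computes the effect of a rapidly oscillating rearrangement on the integrals of $h$ along the orbits. Such rearrangements play here the role of Nash's twists \cite{Na}.

\begin{lem}\label{osc}
Let $df(v)\neq0$, let $b\in C_c^\infty(\Int B)$ satisfy $|\p_vb|<1$, and fix $k$. For $0<\rho\le1$ there are symplectomorphisms $\psi_\rho$ and functions $w_\rho,r_\rho$, all supported in $\supp b$, such that
\begin{equation}\label{osceq}
h\circ\psi_\rho=h+\p_v\big[\Phi_v(z,b(z))\big]+X_fw_\rho+r_\rho .
\end{equation}
Moreover $\int r_\rho=0$, and $\|r_\rho\|_{C^k}\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
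Put $b'=\p_vb$ and $\T=\R/2\pi\mathbb Z$. For $\tau\in[0,1]$ and $\theta\in\T$ the map
$$
z\mapsto Z=z+\tau\, b(z)\cos\theta\; v
$$
is a diffeomorphism, equal to the identity outside $\supp b$. Hence the formula $A_\tau(Z,\theta)=b(z)\sin\theta$ defines a smooth function supported in $\supp b\times\T$. Given $(z,\vartheta)$, determine $\theta$ from $\vartheta=\theta+\tau b'(z)\sin\theta$. Differentiation at fixed $(z,\vartheta)$ gives
\begin{equation}\label{flow0}
\begin{aligned}
\frac{d\theta}{d\tau}&=-\frac{b'\sin\theta}{1+\tau b'\cos\theta}=-\p_vA_\tau,\\
\frac{dZ}{d\tau}&=\Big(b\cos\theta+\frac{\tau bb'\sin^2\theta}{1+\tau b'\cos\theta}\Big)v=(\p_\theta A_\tau)\,v .
\end{aligned}
\end{equation}

Let $\ell$ be a linear function with $X_\ell=v$. Define $\psi_\rho$ as the time one map of the Hamiltonian $\rho A_\tau(Z,\ell(Z)/\rho)$. Along its trajectories the pair consisting of $Z$ and $\theta=\ell(Z)/\rho$ satisfies
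$$
\frac{dZ}{d\tau}=(\p_\theta A_\tau)\,v+\rho X_{A_\tau(\cdot,\theta)},\qquad \frac{d\theta}{d\tau}=-\p_vA_\tau .
$$
This system on $B\times\T$ depends smoothly on $\rho\in[0,1]$, and at $\rho=0$ it is (\ref{flow0}). Therefore
$$
h(\psi_\rho(z))-h(z)=U(z,\ell(z)/\rho,\rho),
$$
where $U(z,\vartheta,\rho)$ is smooth and vanishes for $z\notin\supp b$. At $\rho=0$ the mean of $U$ over $\vartheta$ equals
$$
\frac1{2\pi}\int_0^{2\pi}h(z+b\cos\theta\;v)\,(1+b'\cos\theta)\,d\theta-h(z)=\p_v\big[\Phi_v(z,b(z))\big].
$$
For $\rho>0$ the mean differs from this function by $O(\rho)$ in $C^k$.

Let $U_0$ be $U$ minus its mean, and let $\p_\vartheta^{-1}$ denote the primitive of mean zero. The constant $c=X_f\ell=-df(v)$ is nonzero. After the substitution $\vartheta=\ell/\rho$ we have
$$
U_0=X_f\big(\rho c^{-1}\p_\vartheta^{-1}U_0\big)-\rho c^{-1}\p_t\p_\vartheta^{-1}U_0,
$$
where the last $\p_t$ acts only on the first argument. The last term again has mean zero in $\vartheta$. Repeating this step $k+1$ times leaves a remainder which is $O(\rho)$ in $C^k$. This proves (\ref{osceq}), and integration of (\ref{osceq}) gives $\int r_\rho=0$.
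\end{proof}

Only one derivative of $b$ is restricted in Lemma \ref{osc}. This is the reason why the following theorem needs no bound on the derivatives of the error.

\begin{thm}\label{control}
Let $B=I\times\Sigma$ be a good box for $(f,h)$ and let $C\subset\Int B$ be compact. There is $\ve>0$ with the following property. Suppose that $h=\{f,g\}+e$ on $B$, where
$$
\supp e\subset C,\qquad \int e=0,\qquad \sup_y\Big|\int e(t,y)\,dt\Big|\le\ve .
$$
Then $h=\{f',g'\}$ on $B$ for some $f',g'$ with $f'-f,\ g'-g\in C_c^\infty(\Int B)$. Moreover, every orbit of $X_{f'}$ in $B$ reaches $\p B$.
\end{thm}

\begin{proof}
Since $\p_th\ne0$ on $B$, there is a constant $a$ such that the vectors
$$
v_i^\pm=\pm\p_{y_i}+a\,\p_t,\qquad i=1,\dots,2n-1,
$$
satisfy $dh(v_i^\pm)>0$ on $B$. Also $df(v_i^\pm)\ne0$, by the definition of a box. For small $s$ the function $\Phi_{v_i^\pm}(z,s)$ is $s^2$ times a smooth positive function. Thus there are smooth functions $G_i^\pm(z,\sigma)$, defined for $z\in B$ and small $|\sigma|$, with
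$$
G_i^\pm(z,0)=0,\qquad \Phi_{v_i^\pm}\big(z,G_i^\pm(z,\sigma)\big)=\sigma^2 .
$$
Choose disjoint closed intervals $I_0,I_i^\pm\subset\Int I$. Choose functions $\zeta_0(t),\zeta_i^\pm(t)$ supported in their interiors, whose squares have integral one.

By Lemma \ref{div}, $\int e\,dt=\sum\p_{y_i}V_i$ with $|V_i|+|\p_{y_i}V_i|\le c\,\ve$. Fix $\chi\in C_c^\infty(\Int\Sigma)$, independent of $e$, equal to one on the supports of the $V_i$. For a constant $s\ge c\,\ve$ put
$$
\sigma_i^\pm=\zeta_i^\pm(t)\,\chi(y)\sqrt{s\mp\tfrac12V_i(y)},\qquad b_i^\pm(z)=G_i^\pm(z,\sigma_i^\pm(z)).
$$
The function $\sigma_i^\pm$ and its derivative along $v_i^\pm$ are $O(\sqrt s)$, uniformly in $e$. We fix $s$ so small that $b_i^\pm$ is defined and $|\p_{v_i^\pm}b_i^\pm|<1$, and we take $\ve=s/c$. The function
$$
D=\sum_{i,\pm}\p_{v_i^\pm}\big[\Phi_{v_i^\pm}(z,b_i^\pm)\big]=\sum_{i,\pm}\p_{v_i^\pm}(\sigma_i^\pm)^2
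$$
satisfies
$$
\int D\,dt=\sum_{i,\pm}\pm\p_{y_i}\big(s\chi^2\mp\tfrac12V_i\big)=-\int e\,dt .
$$
Hence $h+D=\{f,g_1\}$ for some $g_1$ with $g_1-g\in C_c^\infty(\Int B)$. On $B_0=I_0\times\Sigma$ we have $D=0$, so $(f,g_1)$ is generating there. Apply Lemma \ref{small}(b) to this pair on $B_0$ and to the compact set $\supp\zeta_0\times\supp\chi$. Take $\eta$ so small that $X_{\tilde f}\,t>0$ whenever $\|\tilde f-f\|_{C^1}<\eta$. Let $k$ be the resulting order of differentiability. None of these data depends on $\rho$.

Now apply Lemma \ref{osc} to each $b_i^\pm$. The resulting maps have disjoint supports, which do not meet $B_0$. Their composition $\psi_\rho$ satisfies
$$
h\circ\psi_\rho=\{f,g_1+w_\rho\}+r_\rho .
$$
Here $w_\rho=0$ on $B_0$, $\int r_\rho=0$ and $r_\rho\to0$ in $C^k$. Put $R_\rho=\int r_\rho\,dt$. Then $r_\rho=\zeta_0^2R_\rho+X_fw'_\rho$, where $w'_\rho\in C_c^\infty(\Int B)$ tends to zero in $C^k$. Thus
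$$
h\circ\psi_\rho=\{f,g_1+w_\rho+w'_\rho\}+\zeta_0^2R_\rho .
$$
For small $\rho$, Lemma \ref{small}(b) removes the last term by a modification supported in $\Int B_0$. We obtain $h\circ\psi_\rho=\{\tilde f,\tilde g\}$ with $X_{\tilde f}\,t>0$ on $B$. The functions $f'=\tilde f\circ\psi_\rho^{-1}$ and $g'=\tilde g\circ\psi_\rho^{-1}$ have the required properties.
\end{proof}

The global rearrangements are built from permutations of small cubes, a method due to Katok \cite{Ka}. A related use of it, to make time averages uniformly small, appears in \cite{Po}.

\begin{lem}\label{mix}
Let $K\subset M$ be compact and connected, with $df\ne0$ on $K$, and let $\Omega$ be an open neighborhood of $K$.

(a) Let $U\subset K$ be a nonempty open subset of $M$. There are a symplectomorphism $\psi$ supported in $\Omega$ and an open set $O\subset\Omega$, meeting every orbit through $K$, such that $\psi(O)\subset U$ and $d(f\circ\psi)=df$ on $O$.

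(b) Let $h,w\in C_0^\infty(M)$ satisfy $h\not\equiv0$, $\supp(h-w)\subset K$ and $7\|w\|_\infty\le\int|h|$. Then $\|h\circ\psi-w\|_f$ can be made arbitrarily small by a symplectomorphism $\psi$ supported in $\Omega$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is a finite union of round balls, each meeting $K$ and relatively compact in a standard chart. Then $\Omega$ is connected. For a Borel set $A$ let $\tau(A)$ be the supremum of the times spent in $A$ by orbit segments of length one. The measure of $A$ is at most $\tau(A)$.

We claim that for every $\eta>0$ there are disjoint closed cubes $Q_1,\dots,Q_N\subset\Omega$, parallel to the axes of these charts and with a common side less than $\eta$, such that
\begin{equation}\label{cover}
\tau\Big(\Omega\setminus\bigcup Q_i\Big)<\eta .
\end{equation}
An orbit segment of length one passes through each ball a bounded number of times, and meets the union $S$ of the boundary spheres at finitely many times. The time it spends in a closed neighborhood of $S$ is upper semicontinuous in the initial point. By Dini's argument, $\tau$ is therefore small on a sufficiently small neighborhood of $S$. In each ball take those cubes of a fine grid which lie in that ball and miss the closures of the preceding balls. Shrink them by a factor close to one. The points of $\Omega$ left uncovered lie near $S$ or in the gaps between the cubes. Since $X_f=(1,\dots,1)$ is transversal to all faces, the time spent in the gaps is small as well. This proves the claim.

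Let $(k_{ij})$ be a doubly stochastic $N\times N$ matrix with rational entries, and let $d$ be their common denominator. For a large multiple $m$ of $d$, divide each $Q_i$ into $m^{2n}$ equal small cubes. The {\it core} of a small cube is the concentric open cube whose side is smaller by the factor $1-\eta'$. The first coordinate sorts the small cubes of $Q_i$ into $m$ layers. Label the layers periodically, so that among any $d$ consecutive layers exactly $dk_{ij}$ have the label $j$. The total number of small cubes with the label $j$ is $m^{2n}$. By Lemma \ref{perm} there is a symplectomorphism $\psi$, supported in $\Omega$, which maps every core with the label $j$ into $Q_j$ by a translation in the standard charts.

All coordinates increase along the orbits at unit speed. Consequently, if an orbit segment of length at most one spends the time $T_i$ in $Q_i$, it spends the time
\begin{equation}\label{time}
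k_{ij}T_i+O(\eta')+O(1/m)
\end{equation}
in the cores of $Q_i$ with the label $j$. This estimate is uniform in the segment. We choose $\eta'$ and $m$ last.

To prove (a), take $k_{ij}=1/N$. For small $\eta$ one of the cubes, say $Q_1$, lies in $U$. A segment starting in $K$ spends in $\Omega$ a time bounded below by a constant $c>0$. If $\eta<c/2$, then $T_i\ge c/(2N)$ for some $i$. By (\ref{time}) we can take for $O$ the union of the cores with the label $1$. On this set $\psi$ preserves $\omega$ and $X_f$, and hence $df$.

To prove (b), put $\delta=\frac17\int|h|$. Let $h_i,w_i$ be the averages of $h,w$ over $Q_i$, and let $\bar h,\bar w$ be the arithmetic means of these numbers. Below $o(1)$ refers to $\eta\to0$. Since $h-w$ is supported in $K$ and has integral zero, $\bar h-\bar w=o(1)$. Since $|h|\le\delta$ outside $K$ and $|\bar w|\le\delta$,
$$
\mu:=\frac1N\sum_j|h_j-\bar h|\ge\int_K|h|-\delta-o(1)\ge5\delta-o(1).
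$$
Let $s_j$ be obtained from the numbers $\operatorname{sign}(h_j-\bar h)$ by subtracting their mean. Then $|s_j|\le2$, $\sum s_j=0$ and $\sum s_jh_j=N\mu$. For small $\eta$ the matrix
$$
k_{ij}=\frac1N\Big(1+\frac{(w_i-\bar w)\,s_j}{\mu}\Big)
$$
is positive and doubly stochastic, and
$$
\sum_jk_{ij}h_j=\bar h+w_i-\bar w=w_i+o(1).
$$
Replace it by a sufficiently close rational doubly stochastic matrix. On a core in $Q_i$ with the label $j$ we have $h\circ\psi-w=h_j-w_i+o(1)$. The function $h\circ\psi-w$ is bounded by $\|h\|_\infty+\delta$ and vanishes outside $\Omega$. Now (\ref{cover}) and (\ref{time}) give $\|h\circ\psi-w\|_f=o(1)$.
\end{proof}

It remains to deal with the critical points of $f$. They must lie in the zero set of $h$, about which we know nothing. Near a maximum of $f$ there are also entire orbits which no rearrangement supported away from the maximum can influence. The following lemma takes care of both difficulties.

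\begin{lem}\label{crit}
Let $h\in C_0^\infty(M)$, $h\not\equiv0$, and let $\delta>0$. There are functions $f,g_0$, a finite union $\Pi$ of disjoint cells and a compact connected set $K\subset M\setminus\Pi$ such that:

(i) the critical points of $f$ lie in $\Int\Pi$, and every orbit of $X_{g_0}$ leaves $\Pi$;

(ii) $\{f,g_0\}=h$ on $\Pi$, and $|\{f,g_0\}|\le\delta$ on $M$;

(iii) $\Int K$ contains a good point with $|h|<\delta$;

(iv) every orbit through $M\setminus\Int\Pi$ either meets $K$, or contains a good point of $\Int\Pi$ with $|h|<\delta$.
\end{lem}

\begin{proof}
{\it The linear model.} Write the Darboux coordinates on $(\R^{2n},\omega_0)$ as $(p,y)$, where $y=(q,z)$ and $z=(z_1,\dots,z_{2n-2})=(p_2,q_2,\dots,p_n,q_n)$. For signs $\epsilon_j=\pm1$ put
$$
S(y)=\frac{\epsilon_1}2\,q^2+\sum_{j=2}^n\frac{j\epsilon_j}2\big((p_j+q)^2+q_j^2\big).
$$
These forms are nondegenerate in $y$, and every index from $0$ to $2n-1$ occurs. Along $X_S$ the coordinate $q$ is constant, the vector $(p_j+q,q_j)$ rotates with frequency $j$, and
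$$
\dot p=-\epsilon_1q-\sum_{j=2}^nj\epsilon_j(p_j+q).
$$
The frequencies are distinct, so $p$ is nonconstant on the time interval $[0,1]$ unless $y=0$. By homogeneity there is $R$ such that, for all choices of signs, the oscillation of $p$ on $[0,1]$ exceeds $8$ whenever $|y(0)|\ge R$. Put
$$
P_k=\{|p|\le k,\ |y|\le kR\},\qquad k=1,\dots,5 .
$$
Gronwall's inequality gives $c>0$ with the following property:

$(*)$ if a vector field differs from $X_S$ by less than $c$ on $P_3$, then $|y|<R$ along each of its complete orbits contained in $P_3$.

Fix $\chi\in C_c^\infty(\Int P_5)$ equal to one on $P_4$, and $\chi_0\in C_c^\infty(\Int P_4)$ equal to one on $P_3$. We shall use four small positive parameters $\alpha,\beta,\kappa,r$. Each is chosen sufficiently small after the preceding ones and after all the objects constructed from them. The notation $o(1)$ refers to $r\to0$.

{\it The charts.} There is an embedded arc $\gamma:[-5,5]\to M$ such that $h_0=h\circ\gamma$ satisfies
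$$
|h_0|<\beta,\qquad\qquad p\,h_0(p)>0\ \text{ and }\ h_0'(p)\ne0\ \text{ for }1\le|p|\le5 .
$$
Indeed, join a point with $h<0$ to a point with $h>0$ by an embedded arc. Choose a small $s>0$ such that $\pm s$ are regular values of $h$ on the arc. Take a subarc on which $h$ passes from $-s$ to $s$ and stays between these values. Extend it slightly at both ends and reparametrize.

By the isotropic neighborhood theorem \cite{MS} there are Darboux coordinates near the arc with $\gamma(p)=(p,0)$. Substitute $(r^2q,rz)$ for $(q,z)$. In the new coordinates $\omega=r^2\omega_0$, so the Hamiltonian fields are $r^{-2}X^0$, where $X^0$ refers to $\omega_0$. As $r\to0$, the chart contains any given bounded part of $[-5,5]\times\R^{2n-1}$, and there $h\to h_0(p)$ with all derivatives.

Fix a Morse function $F_0$ on $M$. For each of its critical points place in the chart a copy of $P_5$, translated in $q$, so that the copies are disjoint. On each copy use centered coordinates. On the copies corresponding to local maxima also replace $(p,q)$ by $(-p,-q)$. In these coordinates put
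$$
A(p,y)=\int_0^ph(s,y)\,ds,\qquad A_0(p)=\lim_{r\to0}A(p,y).
$$
Choose a function $A_1(p)=O(\beta)$ which equals $A_0$ for $|p|\ge1$ and has exactly one critical point, a nondegenerate one. Choose the signs in $S$ so that $A_1+\alpha S$ has the index of the corresponding critical point of $F_0$.

There is a function $F$ on $M$ which equals $A_1+\alpha S+\mathrm{const}$ on each copy of $P_5$ and has no critical points outside the copies. To see this, note that a change of variables near $P_5$ turns $A_1+\alpha S$ into a standard quadratic form plus a constant. Hence each copy embeds, together with its function up to a constant, into a Morse chart of a large multiple of $F_0$. The orientation of the embedding can be reversed by a reflection. By the disc theorem \cite{Pa} these embeddings extend to a diffeomorphism of $M$, and we pull back the multiple of $F_0$.

{\it The functions.} Outside the copies put $f=F$ and $g_0=0$. On each copy put
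$$
f=F+\chi\,(A-A_1+\kappa W),\qquad g_0=r^2\chi_0\,q,\qquad W=e^{-q}+\sum_{j=1}^{2n-2}z_je^{jq}.
$$
Let $\Pi$ be the union of the copies of $P_2$, and let $K$ be the complement of the copies of $\Int P_3$.

At the points of $P_5$ with $|y|\ge R$ we have $\p_yf=\alpha\,\p_yS+O(\beta+\kappa)+o(1)\ne0$. At the points with $|p|\ge1$ we have $\p_pf=A_0'+O(\kappa)+o(1)\ne0$. So the critical points of $f$ lie in the copies of $P_1$. Since $X_{g_0}=-\p_p$ on $P_3$, this proves (i).

On $P_4$ we have $f=A+\alpha S+\kappa W+\mathrm{const}$. Hence $\{f,g_0\}=\p_pf=h$ on $P_3$. Everywhere $\{f,g_0\}=O(\alpha+\beta+\kappa)+o(1)$. This proves (ii). Note also that $|h|<\delta$ on $P_5$.

Next we check that $(f,h)$ is generating on $P_4\cap\{|p|\ge1\}$. It suffices to do this for the fields $X^0$ in the limit $r=0$. There $h=A_0'(p)$ and $X^0_h=A_0''\p_q$ with $A_0''\ne0$, so
$$
(X^0_h)^kf=\kappa\,(A_0'')^k\,\p_q^kW,\qquad k\ge3 .
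$$
By the Vandermonde determinant, the functions $\p_q^kW$ with $3\le k\le2n+1$ have the same linear span as $e^{-q}$ and the $z_je^{jq}$. The latter functions are coordinates on the $y$-space. Thus $dh$ and the differentials of the $(X_h^0)^kf$ span the cotangent space, as required.

At a point with $p=7/2$, $|y|=R$ and $\p_qS\ne0$ we have $X_f^0h=-A_0''\,\p_qf+o(1)\ne0$. This proves (iii).

Finally, let an orbit pass through $x\notin\Int\Pi$ and miss $K$. It lies in one copy of $P_3$. By $(*)$, applied to $\alpha^{-1}X_f^0$, we have $|y|<R$ along it. In particular $|p|\ge2$ at $x$. The orbit cannot stay in $\{|p|\ge1\}$, since $\dot q=r^{-2}h$ would then have a fixed sign and be bounded away from zero. So it contains a segment from $|p|=2$ to $|p|=1$ whose interior lies in $\{1<|p|<2\}$. The function $h$ takes different values at the ends of this segment, because $A_0'$ is strictly monotone there and $r$ is small. Hence $X_fh\ne0$ at an interior point of the segment. This proves (iv).
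\end{proof}

\begin{proof}[Proof of the existence statement]
We may assume $h\not\equiv0$. Put $\delta=\frac1{21}\int|h|$. This number does not change under rearrangements.

{\it Step 1: good points on the orbits.} Take $f,g_0,\Pi,K$ from Lemma \ref{crit}. Apply Lemma \ref{mix}(a) with $\Omega=M\setminus\Pi$ and with $U$ consisting of good points where $|h|<\delta$. Replace $h$ by $h\circ\psi$. Nothing changes near $\Pi$, and the points of $O$ become good. By (iv), every orbit through $K_1=M\setminus\Int\Pi$ now meets the open set
$$
\mathcal G=\{x\notin\p\Pi:\ x\text{ is good},\ |h(x)|<\delta\}.
$$

{\it Step 2: disjoint boxes.} By compactness there are finitely many boxes in $\mathcal G$ whose interiors meet all orbits through $K_1$. We replace them, one box at a time, by disjoint cross-sections. In the current box $I\times\Sigma$, each segment $I\times\{y\}$ meets the previously chosen sections in a finite set, since these are compact and transversal to the flow. So there are a time $t\in\Int I$ and a small parallelepiped $\Sigma_y$ centered at $y$ such that $\{t\}\times\Sigma_y$ lies in $\mathcal G$ and misses the previous sections. Cover $\Sigma$ by finitely many $\Int\Sigma_y$, and make the corresponding times distinct by a small shift.

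Thickening all the sections, we obtain boxes
$$
B_j=[-s,s]\times\Sigma_j\ \subset\ \Int B_j^*,\qquad B_j^*=[-6s,6s]\times\Sigma_j^*\ \subset\ \mathcal G .
$$
The $B_j^*$ are disjoint, and every orbit through $K_1$ meets some $\Int B_j$. The last property holds also for a compact connected neighborhood $K_2$ of $K_1$. Each $B_j^*$ lies either in $\Int\Pi$ or outside $\Pi$. In the second case we call it exterior.

{\it Step 3: making the error small.} For an exterior box choose a cutoff $0\le\chi_j\le1$, supported in $(-2s,2s)\times\Int\Sigma_j^*$ and equal to one on a box $B_j'$ with $B_j\subset\Int B_j'$. Put $u_j=\chi_j(h-\{f,g_0\})$, so that $|u_j|\le2\delta$. The function $u_j(t,y)-u_j(t-4s,y)$ is the $t$-derivative of a function supported in $B_j^*$. Adding these primitives to $g_0$, we obtain $g_1$ such that $w=\{f,g_1\}$ satisfies $|w|\le3\delta$, and $w=h$ on $\Pi$ and on the $B_j'$.

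Apply Lemma \ref{mix}(b) to the compact connected set $K_1\setminus\bigcup\Int B_j'$ and its neighborhood $\Int K_2\setminus\bigcup B_j$. Here the first union is over the exterior boxes and the second is over all boxes. Replace $h$ by the resulting rearrangement. The boxes $B_j$ remain good, because $h$ is unchanged near them. The error
$$
e=h-\{f,g_1\}
$$
is supported in $K_2$ and has integral zero. With $f$, $K_2$ and the boxes fixed, $\|e\|_f$ is as small as we please.

{\it Step 4: moving the error into the boxes.} The following choices do not depend on $e$. Cover $K_2$ by finitely many open sets $O_k$, each meeting $K_2$, such that $\phi^{t_k}(\overline{O_k})\subset\Int B_{j(k)}$ for suitable $t_k$ and $j(k)$. Take a subordinate partition of unity $\pi_k$ on $K_2$. The intersection graph of the $O_k$ is connected. For each edge of a spanning tree fix a bump function of integral one, supported in the corresponding intersection.

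As in \cite{Mo}, we transfer mass along the tree by adding and subtracting multiples of these bumps. The coefficients are linear in the numbers $\int\pi_ke$. In view of (\ref{norm}), this turns $e=\sum\pi_ke$ into a decomposition
\begin{equation}\label{dec}
e=\sum_ke_k,\qquad e_k\in C_c^\infty(O_k),\qquad\int e_k=0,\qquad\|e_k\|_f\le c\,\|e\|_f .
\end{equation}
Now
$$
e_k-e_k\circ\phi^{-t_k}=X_f\int_{-t_k}^0e_k\circ\phi^t\,dt .
$$
Add the integrals on the right to $g_1$ and call the result $g$. Then
$$
h=\{f,g\}+\sum_j\tilde e_j,\qquad \tilde e_j=\sum_{j(k)=j}e_k\circ\phi^{-t_k}.
$$
Each $\tilde e_j$ has integral zero and is supported in a fixed compact subset of $\Int B_j$. Its integrals in $t$ are bounded by a fixed multiple of $\|e\|_f$. If $\|e\|_f$ was made small enough, Theorem \ref{control} applies in each of the disjoint boxes $B_j$. It gives $f',g'$ with $\{f',g'\}=h$ on $M$. Composing with the inverses of the two rearrangements, we obtain a solution for the original function.
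\end{proof}

\section{Regular pairs and commutators}\label{s4}

\begin{proof}[Proof of the regularity statement]
Regularity is invariant under symplectomorphisms, so it suffices to consider the pair $(f',g')$ of Step 4. Let $\mathcal R$ be the open set where this pair is generating. Let $\Gamma$ be the group generated by the flows of $X_{f'}$ and $X_{g'}$. We claim that every $\Gamma$-orbit meets $\mathcal R$.

Near $\p B_j$ we have $f'=f$ and $\{f',g'\}=h$, so $\p B_j\subset\mathcal R$. Let $Z$ be the compact set of points whose $X_f$-orbits miss all the $\Int B_j$. Then $Z\subset\Int\Pi$. If $x\notin Z$, the $X_{f'}$-orbit of $x$ reaches some $\p B_j$. For $x$ in a box this is part of Theorem \ref{control}, and outside the boxes $f'=f$. Further, $g'-g_0$ is supported in the union of the exterior $B_j^*$, of the sets $\phi^t(\overline{O_k})$ with $t$ between $0$ and $t_k$, and of compact subsets of the $\Int B_j$. This union is compact and disjoint from $Z$. Hence $g'=g_0$ near $Z$, and by Lemma \ref{crit}(i) the $X_{g'}$-orbit of any point of $Z$ leaves $Z$. The claim follows.

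Let $\mathcal I=X_{f'}C^\infty(M)+X_{g'}C^\infty(M)$ be the image of the linearization. For every function $u$ and every $\gamma\in\Gamma$ we have $u-u\circ\gamma\in\mathcal I$. Indeed, this holds for the two flows, and the general case follows by telescoping. As in (\ref{dec}), write a given $e\in C_0^\infty(M)$ as a sum of functions $e_k$ of integral zero, such that suitable $\gamma_k\in\Gamma$ move their supports into the interiors of Darboux cubes contained in $\mathcal R$. By Lemma \ref{small}(a), $e_k\circ\gamma_k^{-1}\in\mathcal I$. Therefore $e\in\mathcal I$. This completes the proof of the Single Bracket Theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\{f,g\}=h$. Adding a constant, we may assume $f>0$. As in Polterovich's example, put
$$
f_k=\sqrt{2f/k}\,\cos kg,\qquad g_k=\sqrt{2f/k}\,\sin kg .
$$
The map $(f,g)\mapsto(f_k,g_k)$ has Jacobian one, so $\{f_k,g_k\}=h$.
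\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The condition is clearly necessary. Let $a\ne0$ and $\operatorname{Tr}a=0$. After division by a power of $\nu$ we have $a=h+O(\nu)$, with $h\not\equiv0$ and $\int h=0$. Take a regular pair with $\{f,g\}=h$. Suppose that $F=f+O(\nu)$ and $G=g+O(\nu)$ satisfy
$$
a-\nu^{-1}(F\star G-G\star F)=\nu^ke+O(\nu^{k+1}),\qquad k\ge1 .
$$
The left hand side has trace zero, so $\int e=0$. By regularity $e=\{u,g\}+\{f,v\}$. Replacing $F,G$ by $F+\nu^ku,\ G+\nu^kv$ raises the order of the error. The process converges in the $\nu$-adic topology.
\end{proof}

\section{Examples and open problems}\label{s5}

\noindent{\it Example 1.} Let $M$ be a closed connected oriented surface. Up to the sign convention, $df\wedge dg=\{f,g\}\,\omega$. Thus every exact two-form on $M$ is the pullback of the area form of the plane by a smooth map $M\to\R^2$.

\medskip
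\noindent{\it Example 2.} Let $U\subset M$ be an arbitrarily small ball, and take $h\in C_0^\infty(M)$ equal to one outside $U$. We obtain two smooth functions on $M$ which are canonically conjugate on all of $M\setminus U$. Since $g$ is bounded and increases at unit speed there, every orbit of $X_f$ enters $U$ within a uniformly bounded time.

\medskip
We end with two questions which the present method does not answer.

\smallskip
{\bf Problem 1.} Does (\ref{eq}) have a compactly supported solution for every compactly supported $h$ of integral zero on a connected open symplectic manifold? Our rearrangements slightly enlarge the support of the error, so one needs an analogue of Lemma \ref{crit}(iv) for the outermost orbits.

\smallskip
{\bf Problem 2.} If $M$, $\omega$ and $h$ are real analytic, can $f$ and $g$ be chosen real analytic?

\appendix
\section{Appendix: permutations of small cubes}

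For completeness we prove the variant of Katok's lemma \cite{Ka} used in Section \ref{s3}. Small cubes and their cores are defined as in the proof of Lemma \ref{mix}.

\begin{lem}\label{perm}
Let $\Omega$ be a connected symplectic manifold. Let $Q_1,\dots,Q_N\subset\Omega$ be disjoint closed cubes with a common side, each parallel to the axes of a Darboux chart. For all large $m$ and all $0<\eta'<1$, every permutation of the $Nm^{2n}$ small cubes is realized by a compactly supported symplectomorphism of $\Omega$ which acts on each core as a translation in these charts.
\end{lem}

\begin{proof}
It suffices to realize transpositions. Consider first two adjacent squares in the plane. By the disc theorem and Moser's theorem \cite{Mo}, their cores can be exchanged by an area preserving diffeomorphism which is a translation on each core and has compact support in the interior of the rectangle formed by the squares. Such a diffeomorphism is generated by a compactly supported time dependent Hamiltonian \cite{MS}. Two adjacent small cubes form the product of such a rectangle with a cube of dimension $2n-2$. Multiply the Hamiltonian by a cutoff in the remaining variables, equal to one near the core of that cube. This exchanges the two cores and leaves all other small cubes fixed. Hence all permutations within one connected grid are realized.

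Extend the grid of each $Q_i$ to a slightly larger concentric cube, these larger cubes being disjoint and contained in $\Omega$. Fix a point $x_i\notin Q_i$ inside the larger cube, in the same relative position for all $i$. The set $\Omega\setminus\bigcup Q_i$ is connected, so its compactly supported Hamiltonian diffeomorphisms act transitively on pairs of germs of Darboux charts at distinct points. For $i\ne j$ choose one of them, $\gamma_{ij}$, which exchanges neighborhoods of $x_i$ and $x_j$ by translations. For large $m$ it exchanges a small cube of the extended grid at $x_i$ with the corresponding one at $x_j$.

To transpose a small cube of $Q_i$ with a small cube of $Q_j$, first exchange them with these two outer cubes. Then apply $\gamma_{ij}$, and undo the first exchanges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A.~A. Albert, B. Muckenhoupt, On matrices of trace zero, Michigan Math. J. 4 (1957), 1--3.

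\bibitem{ALD} A. Avez, A. Lichnerowicz, A. Diaz-Miranda, Sur l'alg\`ebre des automorphismes infinit\'esimaux d'une vari\'et\'e symplectique, J. Differential Geom. 9 (1974), 1--40.

\bibitem{BG} J. Barge, \'E. Ghys, Cocycles d'Euler et de Maslov, Math. Ann. 294 (1992), 235--265.

\bibitem{Br} G. Brown, On commutators in a simple Lie algebra, Proc. Amer. Math. Soc. 14 (1963), 763--767.

\bibitem{BO} L. Buhovsky, Y. Ostrover, On the uniqueness of Hofer's geometry, Geom. Funct. Anal. 21 (2011), 1296--1330.

\bibitem{BS} L. Buhovsky, M. Stoki\'c, Flexibility of the adjoint action of the group of Hamiltonian diffeomorphisms, preprint, 2023.

\bibitem{Ca} E. Calabi, On the group of automorphisms of a symplectic manifold, in: Problems in Analysis, Princeton Univ. Press, 1970, 1--26.

\bibitem{CDK} G. Cupini, B. Dacorogna, O. Kneuss, On the equation $\det\nabla u=f$ with no sign hypothesis, Calc. Var. Partial Differential Equations 36 (2009), 251--283.

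\bibitem{DKR} A. Dubouloz, B. Kunyavski\u\i, A. Regeta, Bracket width of simple Lie algebras, Doc. Math. 26 (2021), 1601--1627.

\bibitem{EP} M. Entov, L. Polterovich, Calabi quasimorphism and quantum homology, Int. Math. Res. Not. (2003), 1635--1676.

\bibitem{Fe} B. Fedosov, Deformation Quantization and Index Theory, Akademie Verlag, 1996.

\bibitem{GG} J.-M. Gambaudo, \'E. Ghys, Commutators and diffeomorphisms of surfaces, Ergodic Theory Dynam. Systems 24 (2004), 1591--1617.

\bibitem{Gr} M. Gromov, Partial Differential Relations, Springer, 1986.

\bibitem{Hu} V. Humili\`ere, Hamiltonian pseudo-representations, Comment. Math. Helv. 84 (2009), 571--585.

\bibitem{Ka} A.~B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, Math. USSR Izv. 7 (1973), 535--571.

\bibitem{Kn} O. Kneuss, On the equation $\det\nabla\varphi=f$ prescribing $\varphi=0$ on the boundary, Differential Integral Equations 25 (2012), 1037--1052.

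\bibitem{MS} D. McDuff, D. Salamon, Introduction to Symplectic Topology, 3rd ed., Oxford Univ. Press, 2017.

\bibitem{Mo} J. Moser, On the volume elements on a manifold, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

\bibitem{NT} R. Nest, B. Tsygan, Algebraic index theorem, Comm. Math. Phys. 172 (1995), 223--262.

\bibitem{Pa} R.~S. Palais, Extending diffeomorphisms, Proc. Amer. Math. Soc. 11 (1960), 274--277.

\bibitem{Po} L. Polterovich, Hamiltonian loops from the ergodic point of view, J. Eur. Math. Soc. 1 (1999), 87--107.

\bibitem{Sh} K. Shoda, Einige S\"atze \"uber Matrizen, Japan. J. Math. 13 (1936), 361--365.

\end{thebibliography}
\end{document}
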